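\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}

\def\pack{{\tt PACK}}
\def\eps{\epsilon}

\title{Packing Hamilton cycles throughout the random graph and digraph processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the number of edge-disjoint Hamilton cycles in a random digraph. Suppose that the $n(n-1)$ possible arcs on $[n]$ are inserted one at a time in random order. We show that asymptotically almost surely, at every step, this number equals the smaller of the minimum in-degree and the minimum out-degree. This solves the packing problem for $D(n,p)$ exactly, for every $p$. We also prove the corresponding statement for the whole of the random graph process, which answers a question of Frieze.
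\end{abstract}

\section{Introduction}

It has long been known that the Hamiltonicity of a random graph is governed by its minimum degree. Bollob\'as~\cite{B84} and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that the random graph process becomes Hamiltonian at the moment its minimum degree reaches two. In 1985 Bollob\'as and Frieze~\cite{BF} extended this to packings. For fixed $k$, the first graph of minimum degree $k$ has $\lfloor k/2\rfloor$ edge-disjoint Hamilton cycles and, if $k$ is odd, a further matching of size $\lfloor n/2\rfloor$. Frieze and Krivelevich~\cite{FK} conjectured that $G(n,p)$ has $\lfloor\delta/2\rfloor$ edge-disjoint Hamilton cycles for every $p$. This was proved in the combined work of Knox, K\"uhn and Osthus~\cite{KKO}, Krivelevich and Samotij~\cite{KS}, and K\"uhn and Osthus~\cite{KO2}.

Those three papers concern a single density fixed in advance, and do not cover the moments at which the minimum degree increases. The first problem in Frieze's bibliography~\cite{Fbib} asks whether the theorem of Bollob\'as and Frieze holds throughout the process, that is, for all $k$ at once. A recent theorem of Chen, Chen, Im and Wang~\cite{CCIW} on pseudorandom host graphs gives the hitting time for even $k\le c\log n$.

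Much less is known about digraphs. Frieze~\cite{F88} found the hitting time for one Hamilton cycle, and Anastos and Briggs~\cite{AB} proved, in a stronger online form, the result for any fixed number of cycles. Ferber, Kronenberg and Long~\cite{FKL} found $(1-o(1))np$ edge-disjoint Hamilton cycles in $D(n,p)$ when $np\gg\log^4n$. For dense digraphs there is the decomposition theorem of K\"uhn and Osthus~\cite{KO1}, which they applied to random tournaments in~\cite{KO2}. Cooper and Frieze~\cite{CF} treat sparse digraphs conditioned on a constant minimum degree. We know of no exact result for $D(n,p)$ when $p=o(1)$ and $np\ge(1+\eps)\log n$.

In this paper we solve both problems, for all densities simultaneously. Our starting point is the way in which Anastos, Frieze and Gao~\cite{AFG} handle the critical window for Hamiltonicity in the stochastic block model. They identify a small set of problematic vertices from a first round of exposure, and cover these vertices by short ``green'' paths, using edges of a kind that is otherwise held back. The Hamilton cycle is then completed by operations that never break a green path. We do this for all the cycles of the packing at once, building the green paths from the first $k$ edges to arrive at each problematic vertex. The hitting time then plays no further role, every other vertex has degree to spare, and the pairs of non-problematic vertices are still available for sprinkling. Other ideas that we borrow are credited in Section~\ref{sec:overview}.

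\section{The main results}

We treat the {\em directed} and the {\em undirected} case together. Let $V=[n]$. A {\em pair} consists of two distinct vertices, and is ordered in the directed case and unordered otherwise. Give the pairs independent uniform arrival times in $[0,1]$. Let $\Gamma(p)$ consist of the pairs that have arrived by time $p$, and let $\Gamma_m$ consist of the first $m$ pairs to arrive. Thus $\Gamma(p)$ is $D(n,p)$ or $G(n,p)$, and $(\Gamma_m)$ is the random digraph or graph process.

In a digraph every vertex has two {\em degrees}, its in-degree and its out-degree, and $\delta$ and $\Delta$ denote the least and greatest of all the degrees. Hamilton cycles in digraphs are consistently directed. In a graph, the prefixes ``in'' and ``out'' are to be ignored. We write $e(A,T)$ for the number of $(a,t)\in A\times T$ such that $at$ is an edge. A {\em linear forest} is a union of vertex-disjoint directed paths, possibly of length zero. Throughout, $\ell=\log n$ and $n$ is large. An event holds asymptotically almost surely (a.a.s.) if its probability tends to 1. Implied constants are absolute; in particular they do not depend on $k$.

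\begin{thm}\label{thm:main}
A.a.s.\ the following hold for all $m$ simultaneously.
\begin{enumerate}
\item[(a)] In the directed case, $\Gamma_m$ contains $\delta(\Gamma_m)$ edge-disjoint Hamilton cycles.
\item[(b)] In the undirected case, $\Gamma_m$ contains $\lfloor\delta(\Gamma_m)/2\rfloor$ edge-disjoint Hamilton cycles and, if $\delta(\Gamma_m)$ is odd, a matching of size $\lfloor n/2\rfloor$ that is edge-disjoint from them.
\end{enumerate}
\end{thm}

The number of cycles is clearly best possible. Since $\Gamma(p)$ is one of the $\Gamma_m$, we obtain the following.

\begin{cor}
For every $p=p(n)\in[0,1]$, the maximum number of edge-disjoint Hamilton cycles in $D(n,p)$ is a.a.s.\ equal to the smaller of its minimum in-degree and its minimum out-degree.
\end{cor}

Let $\nu=1$ in the directed case and $\nu=2$ in the undirected case. Given $1\le k\le n-1$, put
\[
h=\lfloor k/\nu\rfloor,\qquad \tau_k=\min\{p:\ \delta(\Gamma(p))\ge k\}.
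\]
We speak of the {\em odd case} if $\nu=2$ and $k$ is odd. Let $\pack_k$ be the property of containing $h$ Hamilton cycles and, in the odd case, a matching of size $\lfloor n/2\rfloor$, all edge-disjoint. This property is increasing. So Theorem~\ref{thm:main} says exactly that a.a.s.\ $\Gamma(\tau_k)\in\pack_k$ for every $k$.

\section{Small degrees}

The minimum degree lies well below the average degree. This is the source of the spare edges that we use.

\begin{lemma}\label{lem:mindeg}
Suppose that $np(1-p)\ge\ell^{200}$ and let $\sigma=\sqrt{np(1-p)\ell}$. With probability at least $1-n^{-10}$ we have $\delta(\Gamma(p))<(n-1)p-1.35\sigma$.
\end{lemma}
\begin{proof}
Fix a set $S$ of $\lceil n^{0.95}\rceil$ vertices. By Bernstein's inequality, with probability $1-n^{-\omega(1)}$ no vertex of $S$ has out-degree into $S$ exceeding its mean by $0.01\sigma$. The out-degrees of these vertices into $V\setminus S$ are independent binomial variables of variance $(1-o(1))\sigma^2/\ell$. By the de Moivre--Laplace estimate~\cite[Chapter~1]{Bbook}, each is more than $1.36\sigma$ below its mean with probability $n^{-1.36^2/2-o(1)}\ge n^{-0.93}$. The probability that this happens to none of them is at most $\exp(-n^{0.02})$.
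\end{proof}

Let $L\subseteq V$ be a set of {\em problematic} vertices, and let $W=V\setminus L$. Call a pair {\em early} if, for some $v\in L$, it is one of the first $k$ pairs to arrive at $v$. In the directed case this means one of the first $k$ leaving $v$ or one of the first $k$ entering $v$. Every early pair is an edge of $\Gamma(\tau_k)$. Moreover, the early edges are determined by the arrival times of the pairs that meet $L$.

A {\em green system} is a union of vertex-disjoint directed paths, each with two or three edges, whose set of internal vertices is exactly $L$. In the undirected case we are free to choose the directions.

\begin{lemma}\label{lem:green}
Suppose that every vertex is joined to $L$ by at most $\kappa$ early edges, where $1\le\kappa\le k/10$. Then the early edges contain green systems $P_1,\dots,P_h$ and, in the odd case, a matching $M_0$ of $L$ into $W$, all edge-disjoint.
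\end{lemma}
\begin{proof}
Each vertex of $L$ has at least $k-\kappa\ge\kappa$ early edges to $W$. So in the odd case Hall's theorem gives $M_0$, which we remove. If $\nu=2$, direct the early edges inside $L$ arbitrarily. Since $2\kappa\le h$, we can greedily colour the early edges inside $L$ from $[h]$ so that edges sharing a vertex get different colours.

Suppose that $v\in L$ has $a^+$ outgoing and $a^-$ incoming early edges inside $L$. Select $h-a^+$ early edges from $v$ to $W$ and $h-a^-$ early edges from $W$ to $v$. If $\nu=2$, this is possible because $v$ still has at least $2h$ early edges, and we direct the selected edges accordingly. Split each $v\in L$ into $v^+$ and $v^-$, carrying the selected outgoing and incoming edges respectively. The selected edges now form a bipartite graph with $W$ as one side.

Give each edge at $v^+$ the list of the $h-a^+$ colours not yet used on edges leaving $v$, and do likewise at $v^-$. Every vertex of $W$ has degree at most $\kappa\le h-a^{\pm}$. Borodin, Kostochka and Woodall~\cite{BKW} proved that a bipartite graph has a proper edge colouring from given lists whenever every edge $xy$ has a list of size at least $\max\{d(x),d(y)\}$. Take such a colouring, and let $P_i$ consist of all edges of colour $i$. In $P_i$ every vertex of $L$ has one incoming and one outgoing edge, at most one of which lies inside $L$, and every vertex of $W$ meets at most one edge. So $P_i$ is a green system.
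\end{proof}

In the odd case we write $W_0=W\setminus V(M_0)$. Alternate edges of a cycle with vertex set $W_0$ extend $M_0$ to a matching of size $\lfloor n/2\rfloor$, so we will look for such a cycle.

\section{Edge distribution, factors and cycles}

Lei and Rinaldo~\cite[Theorem~5.2]{LR} proved the following for all $c,r>0$. If a random graph has independent edges of probability at most $p$, and $np\ge c\log n$, then with probability at least $1-n^{-r}$ its adjacency matrix is within $C(c,r)\sqrt{np}$ of its mean in operator norm. Viewing a digraph as a bipartite graph, we deduce our next lemma.

\begin{lemma}\label{lem:disc}
There is a constant $C$ such that, if $np\ge\ell/30$, then with probability at least $1-n^{-10}$,
\begin{equation}\label{disc}
\big|e(A,T)-p|A||T|\big|\le C\sqrt{np|A||T|}\quad\text{for all }A,T\subseteq V
\end{equation}
holds in $\Gamma(p)$. In the directed case this remains true if each loop is added independently with probability $p$.
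\end{lemma}

The proofs of the next two lemmas are deferred to Section~\ref{sec:technical}.

\begin{lemma}\label{lem:factor}
Let $r,y>0$ and $0\le\beta,\kappa\le y/1000$, with $\kappa\le r/2$. Let $H$ be a digraph on $N$ vertices, possibly with loops, such that $\delta(H)\ge r+y/20$ and
\[
\big|e(A,T)-(r+y)|A||T|/N\big|\le\beta\sqrt{|A||T|}\quad\text{for all }A,T\subseteq V(H).
\]
Let $f^+,f^-:V(H)\to[r-\kappa,r]$ be integer-valued functions with equal sums. Then $H$ has a spanning subdigraph with out-degrees $f^+$ and in-degrees $f^-$.
\end{lemma}

\begin{lemma}\label{lem:robust}
Let $H$ be a graph or digraph on $N$ vertices, where $\sqrt n\le N\le n$ and $\delta(H)\ge0.9N$. Keep each edge independently with probability at least $\ell^3/N$. The result is Hamiltonian with probability at least $1-n^{-10}$.
\end{lemma}

We also quote two decomposition theorems. The first is usually stated for regular digraphs; the form below follows by adding vertices and edges.

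\begin{thm}[Alon; see {\cite[Section~5.5]{AS}}]\label{thm:alon}
The edges of a loopless digraph with all degrees at most $d$, where $d\ge2$, can be partitioned into $d+O(d^{3/4}\log^{1/2}d)$ linear forests.
\end{thm}

A graph or digraph on $V$ is a {\em robust $(\mu,\eta)$-expander} if, for every $S$ with $\eta n\le|S|\le(1-\eta)n$, at least $|S|+\mu n$ vertices have at least $\mu n$ in-neighbours in $S$.

\begin{thm}[K\"uhn and Osthus~\cite{KO1,KO2}]\label{thm:KO}
For every $\alpha>0$ there is $\eta>0$ such that the following holds for every $\mu>0$ and all large $n$. Let $H$ be an $r$-regular digraph on $V$, or an $r$-regular graph on $V$ with $r$ even, where $r\ge\alpha n$. If $H$ is a robust $(\mu,\eta)$-expander, then its edges can be partitioned into Hamilton cycles.
\end{thm}

\section{Overview of the proof of Theorem~\ref{thm:main}}\label{sec:overview}

Let $\kappa_0=8000$ and $K=20\kappa_0$. For each fixed $k$ we a.a.s.\ have $\Gamma(\tau_k)\in\pack_k$, by~\cite{BF} in the undirected case and by~\cite{F88,AB} in the directed case. This disposes of $k<K$. The remaining values fall into three cases:
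\[
\text{(1) } K\le k\le\ell^{300};\qquad \text{(2) } \ell^{300}<k\le n/100;\qquad\text{(3) } k>n/100.
\]
We show that $\Gamma(\tau_k)\notin\pack_k$ has probability $n^{-\Omega(1)}$ for each $k$ in Case~1, and $O(n^{-5})$ for each $k$ in Case~2. In Case~3 we treat all $k$ together. The theorem then follows from the union bound.

In Cases~1 and~2 we first expose $\Gamma(p_0)$, for a deterministic $p_0$ a little below $\tau_k$, and call its edges {\em blue}. We use it to define $L$. Next we expose the arrival times of all pairs meeting $L$, and apply Lemma~\ref{lem:green}. At this point the arrival times of the non-blue pairs inside $W$ are independent and uniform on $(p_0,1]$. Those arriving soon after $p_0$ are used to complete the cycles.

In Case~1 we extend the green edges to an $h$-regular digraph, and split it into $h$ permutations. A symmetry argument shows that each has few cycles, and we merge these by double rotations that avoid $L$. For a single directed Hamilton cycle this plan goes back to Karp~\cite{Karp} and Frieze~\cite{F88}. We organise the merging with fake edges, as in~\cite{A}.

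In Case~2 we need no rotations. We split a nearly regular graph into linear forests and close up each forest with random edges. Ferber, Kronenberg and Long~\cite{FKL} complete path systems in this way, and Dragani\'c, Glock, Munh\'a Correia and Sudakov~\cite{DGMS} used linear arboricity for the dual covering problem. One such round needs more random edges than we can afford to waste. So, following an idea of Knox, K\"uhn and Osthus~\cite{KKO}, we feed the unused edges into a further round. Three rounds suffice.

In Case~3 we find a regular subgraph of the right degree and apply Theorem~\ref{thm:KO}, as is done for a fixed density in~\cite{KO2}.

\section{Proof of Theorem~\ref{thm:main}: when $K\le k\le\log^{300}n$}

\subsection{The exposure}
Define
\[
w=\sqrt{(k+\ell)\ell},\qquad np_0=k+w/10,\qquad np_1=k+w/5.
\]
Let $b=p_0$ if $\nu=1$, and $b=1-\sqrt{1-p_0}$ if $\nu=2$. Let $B$ be the random digraph containing each element of $V\times V$, loops included, independently with probability $b$. We generate $\Gamma(p_0)$ from $B$ by discarding loops and, if $\nu=2$, forgetting directions and multiplicities.

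Put $y_0=nb-h$. Then $y_0\ge w/20$ and $\ell/20\le nb\le1.1(k+\ell)$. Let $L$ be the set of vertices with in-degree or out-degree less than $h+y_0/2$ in $B$. Expose the arrival times of the pairs meeting $L$. Call a pair inside $W$ {\em red} if it arrives in $(p_0,p_1]$.

Let $\widehat B$ be the undirected multigraph formed by the edges of $B$ and the non-blue early edges. We count loops and double edges as cycles of length 1 and 2. Consider the following properties, all of which are determined by what has been exposed.
\begin{enumerate}
\item[(T1)] Every ball of radius $10\kappa_0$ in $\widehat B$ contains fewer than $\kappa_0$ vertices of $L$.
\item[(T2)] No cycle of $\widehat B$ of length at most $10\kappa_0+1$ has a vertex in $L$ or adjacent to $L$.
\item[(T3)] Every set of $t\le\ell^{1000}$ vertices spans at most $1.1t$ edges of $\widehat B$.
\item[(T4)] $|L|\le n^{1-1/8000}$, $\Delta(B)\le\ell^{301}$, and $\widehat B$ has at most $\ell^{700}$ double edges.
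\item[(T5)] $B$ satisfies \eqref{disc} with $p=b$.
\end{enumerate}

\begin{lemma}\label{lem:typical}
With probability $1-n^{-\Omega(1)}$, properties (T1)--(T5) hold and $\tau_k>p_1$.
\end{lemma}

Given (T1), Lemma~\ref{lem:green} applies with $\kappa=2\kappa_0$. We apply it by a fixed rule, and call the directed edges of $P_1\cup\dots\cup P_h$ {\em green}.

\begin{lemma}\label{lem:paths}
With probability $1-n^{-\Omega(1)}$ we can find, without exposing any more arrival times, linear forests $F_1,\dots,F_h$ spanning $V$ and, in the odd case, a linear forest $F_0$ spanning $W_0$, such that:
\begin{enumerate}
\item[(a)] they consist of green edges and blue edges inside $W$, and no pair is used twice;
\item[(b)] they have at most $\ell^{701}$ paths in total, all with both ends in $W$;
\item[(c)] every vertex is the first vertex of at most two of these paths, and the last vertex of at most two.
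\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:rotate}
Condition on an outcome satisfying (T4) and the conclusion of Lemma~\ref{lem:paths}. With probability $1-n^{-\Omega(1)}$ there are edge-disjoint cycles $C_i$, one for each $F_i$, such that $V(C_i)=V(F_i)$ and every edge of $C_i$ is red or belongs to $F_i$.
\end{lemma}

\noindent{\em Proof of Theorem~\ref{thm:main} (Case 1).} If $\tau_k>p_1$, then all blue, red and early edges lie in $\Gamma(\tau_k)$. So the three lemmas give $\Gamma(\tau_k)\in\pack_k$ with probability $1-n^{-\Omega(1)}$.\qed

\subsection{Proof of Lemma~\ref{lem:typical}}
Let $\lambda=np_1$ and $j=k-1$. A fixed set $S$ of $\lceil n^{0.4}\rceil$ vertices spans no edge of $\Gamma(p_1)$ with probability $1-n^{-0.2+o(1)}$. The out-degrees from $S$ into $V\setminus S$ are independent, and each equals $j$ with probability
\[
(1+o(1))e^{-\lambda}\frac{\lambda^j}{j!}\ge\frac{1}{3\sqrt j}\exp\left(-\frac{(\lambda-j)^2}{\lambda}\right)\ge n^{-0.2-o(1)}.
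\]
Here we used $\lambda-j=w/5+1$ and $\lambda\ge(k+\ell)/5$. Hence $\tau_k>p_1$ with the required probability.

Let $p^+=\ell^{301}/n$. By the Chernoff bound, $\tau_k\le p^+$ with probability $1-n^{-\omega(1)}$. In that event $\widehat B$ lies in the multigraph $B^+$ formed by $B$ and $\Gamma(p^+)\setminus\Gamma(p_0)$. So it suffices to prove (T1)--(T4) for $B^+$. A given multigraph with $j$ edges is contained in $B^+$ with probability at most $(2p^+)^j$.

Let $S$ be a set of bounded size. If $v\in S\cap L$, then $v$ has fewer than $nb-y_0/2$ edges of $B$ to $V\setminus S$, or fewer than this many from $V\setminus S$. These events, one for each $v\in S$, are independent of each other and of the edges inside $S$. Each has probability at most
\[
2\exp\left(-(1-o(1))\frac{y_0^2}{8nb}\right)\le n^{-1/4000}.
\]
If (T1) fails, there is a tree of bounded size with $\kappa_0$ vertices in $L$. The expected number of these is at most $n\ell^{O(1)}n^{-\kappa_0/4000}=n^{-1+o(1)}$. If (T2) fails, there is a connected unicyclic subgraph of bounded size that meets $L$. The expected number of these is at most $\ell^{O(1)}n^{-1/4000}$.

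For (T3) put $j=\lfloor1.1t\rfloor+1$, so that $j-t>j/11$. The expected number of $t$-sets spanning at least $j$ edges is at most $n^t(2t^2p^+)^j\le n^{-j/12}$, and we sum over $t$. The first part of (T4) follows from Markov's inequality, and the other two parts from the Chernoff bound. Finally, (T5) follows from Lemma~\ref{lem:disc}.\qed

\subsection{Proof of Lemma~\ref{lem:paths}}
Let $U$ be the set of vertices of $W$ that have no neighbour in $L$ in $\widehat B$. For $v\in W$, let $f^+(v)$ be $h$ minus the number of green edges leaving $v$, and let $f^-(v)$ be $h$ minus the number entering $v$. Every vertex of $L$ has green in-degree and out-degree $h$, so $f^+$ and $f^-$ have equal sums. On $U$ both functions equal $h$.

\begin{claim}\label{cl:factor}
If (T1)--(T5) hold, then $B[W]$ has a subdigraph with degrees $f^{\pm}$. In the odd case it has, in addition and edge-disjointly, a 1-regular subdigraph with vertex set $W_0$.
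\end{claim}
\begin{proof}
By (T1), every vertex has $O(1)$ edges to $L$ and, in the odd case, to $V(M_0)$. So the degrees in $B[W]$ and $B[W_0]$ are at least $h+y_0/2-O(1)\ge nb/2-O(1)$. By (T4), $|L|b=o(1)$.

In the odd case, apply Lemma~\ref{lem:factor} to $B[W_0]$ with $r=1$, $\kappa=0$, $y=|W_0|b-1$ and $\beta=C\sqrt{nb}$, and remove the resulting subdigraph. This changes $e(A,T)$ by at most $\sqrt{|A||T|}$. In every case, now apply Lemma~\ref{lem:factor} to what remains of $B[W]$, with
\[
r=h,\qquad \kappa=2\kappa_0,\qquad y=|W|b-h=y_0-o(1),\qquad\beta=C\sqrt{nb}+1=O(y/\sqrt\ell).\qedhere
\]
\end{proof}

\begin{claim}\label{cl:cycle}
If (T1) and (T2) hold, then every cycle of $\widehat B$ meets $U$, and at most a fifth of its edges meet $L$.
\end{claim}
\begin{proof}
A cycle of length at most $10\kappa_0$ lies in $U$, by (T2). On a longer cycle, any $10\kappa_0$ consecutive vertices include fewer than $\kappa_0$ from $L$, by (T1). Averaging gives the second assertion. Suppose that none of these consecutive vertices lies in $U$. Then each is equal or adjacent to one of fewer than $\kappa_0$ vertices of $L$. Some vertex of $L$ is therefore adjacent to at least three of them, and so lies on a cycle of length at most $10\kappa_0+1$. This contradicts (T2).
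\end{proof}

We now choose permutations with few cycles. For this step we condition only on $L$, on the edges of $B$ meeting $L$, and on the arrival times of the pairs meeting $L$. These determine $U$ and whether Lemma~\ref{lem:green} applies. If it does, they also determine $M_0$ and the green edges. The digraph $B[W]$ is now a binomial random digraph with loops, conditioned on lower bounds for its degrees. The bound on the in-degree is the same for all vertices of $U$.

Let $\pi$ be a uniformly random permutation of $U$, chosen independently and extended to $V$ by the identity. Put
\[
B'=\{(u,v):\ (u,\pi(v))\in B[W]\}.
\]
For every value of $\pi$, the digraph $B'$ has the same conditional distribution as $B[W]$. Hence $B'$ is independent of $\pi$.

Since $f^-$ is constant on $U$, and $U\subseteq W_0$ in the odd case, $B'$ has the subdigraphs of Claim~\ref{cl:factor} whenever $B[W]$ does. Choose them in $B'$ by a rule that does not look at $\pi$. Adding the green edges to the first of them gives an $h$-regular digraph on $V$. By K\H{o}nig's theorem it splits into permutations $\phi_1,\dots,\phi_h$ of $V$, which we again choose without looking at $\pi$. In the odd case the second subdigraph is a permutation $\phi_0$ of $W_0$.

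The permutations $\pi\circ\phi_i$ are edge-disjoint as digraphs. No green edge meets $U$, so they consist of green edges and edges of $B[W]$. Let $\psi_i$ be the permutation of $U$ that sends each vertex to the next vertex of $U$ on its $\phi_i$-cycle. The corresponding permutation for $\pi\circ\phi_i$ is $\pi\circ\psi_i$, which is uniformly distributed. The number $X$ of its cycles satisfies $\mathbb E\,2^X=|U|+1$. Thus with probability $1-n^{-\omega(1)}$, each $\pi\circ\phi_i$ has at most $\ell^2$ cycles that meet $U$.

Assume this, together with (T1)--(T5). By Claim~\ref{cl:cycle}, the permutations $\pi\circ\phi_i$ have at most $Q=\ell^{303}$ cycles altogether. These cycles are edge-disjoint in $\widehat B$.

\begin{claim}
We can select an edge inside $W$ from each of these cycles so that the selected edges are vertex-disjoint.
\end{claim}
\begin{proof}
First consider the cycles of length at most $10Q$. Suppose that the union of a nonempty family of them has $t$ vertices and $e$ edges. Then $t\le e\le1.1t$, by (T3). A vertex lying on two or more cycles of the family has degree $d\ge4$ in the union, and so $d\le2(d-2)$. Hence at most $4(e-t)\le0.4e$ edges meet such vertices. At most $0.2e$ edges meet $L$, by Claim~\ref{cl:cycle}. So some cycle has an edge inside $W$ that meets no other cycle of the family. Select this edge, remove its cycle from the family, and repeat.

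Each longer cycle has at least $8Q$ edges inside $W$, and at most $4Q$ of them meet an edge selected earlier. So we can finish greedily.
\end{proof}

Obtain $F_i$ from $\pi\circ\phi_i$ by deleting the selected edges and all edges that belong to double edges of $\widehat B$. Every loop used is a cycle and has been deleted, so (a) holds. The double edges lie inside $W$ by (T2), are vertex-disjoint by (T3), and number at most $\ell^{700}$ by (T4). This gives (b) and (c).\qed

\subsection{Proof of Lemma~\ref{lem:rotate}}
The non-blue pairs inside $W$ are red independently, with probability at least $\ell/(10n)$. Give each of them ten independent coins with success probability $q=\ell/(100n)$. We may couple so that a pair is red whenever one of its coins succeeds. To {\em test} a pair is to look at its next unused coin; blue pairs are always skipped. To {\em ask} a vertex is to test, once each, a set of pairs containing that vertex. No vertex will be asked more than four times, so the coins do not run out.

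Join the paths of each $F_i$ into a single directed cycle by {\em fake} edges. We will eliminate the fake edges one at a time. Throughout, and across all $i$, we maintain a set $Z$ of spent vertices. Initially $Z$ consists of $L$ and the ends of all fake edges. We will always have $|Z|=o(n)$. An edge is {\em clean} if it has no end in $Z$.

Delete a fake edge from its current cycle. Split the resulting path into a first half and a second half, with one edge between them. We first rearrange the second half, keeping its first vertex and its vertex set fixed. We keep a list of {\em active} paths, which initially contains only the second half itself. One step consists of removing a path $u_1\dots u_N$ from the list and doing the following.
\begin{enumerate}
\item[(i)] Ask $u_N$, testing $(u_N,u_{a+1})$ for all clean edges $u_au_{a+1}$ with $a+1\le N/2$. If no test succeeds, the step fails. Otherwise fix one successful $a$, and add $u_a$ and $u_{a+1}$ to $Z$.
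\item[(ii)] Ask $u_a$, testing $(u_a,u_{c+1})$ for all clean edges $u_cu_{c+1}$ with $c>N/2$ even. If fewer than two tests succeed, the step fails. Otherwise fix two successful values of $c$. For each of them, add $u_c$ and $u_{c+1}$ to $Z$, and make the path
\[
u_1\dots u_a\ u_{c+1}\dots u_N\ u_{a+1}\dots u_c
\]
active.
\end{enumerate}

We have $N=n/2-o(n)$. By (T4) and $|Z|=o(n)$, each of (i) and (ii) tests at least $n/20$ pairs. So, whatever the history, a step fails with probability at most $\eps=n^{-1/3000}$. The number of active paths starts at 1, falls by one after a failure, and rises by one otherwise. Compare it with a biased random walk. With probability $1-O(\eps)$ we can make $\lceil n^{0.6}\rceil$ steps and finish with at least $n^{0.6}/2$ active paths. Their last vertices are distinct and have never been asked.

Do the same in the first half with all directions reversed, keeping its last vertex fixed. This gives at least $n^{0.6}/2$ rearrangements with distinct first vertices. Now ask each of the last vertices found in the second half, testing the pairs from it to each of these first vertices. By (T4) at least $n^{1.2}/5$ pairs are tested, so with probability $1-n^{-\omega(1)}$ one of them succeeds. It closes a cycle on the same vertex set with one fewer fake edge.

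There are at most $\ell^{701}$ fake edges, and each adds $O(n^{0.6})$ vertices to $Z$. So indeed $|Z|=o(n)$, and the total failure probability is $n^{-\Omega(1)}$. By Lemma~\ref{lem:paths}(c), an end of a fake edge is asked at most four times. Any other vertex is asked at most once.

Finally, consider a red edge inserted while a given fake edge is being eliminated. It has an end that was outside $Z$ before this elimination began, and both its ends are in $Z$ afterwards. Hence no red edge is inserted in two different eliminations, and the final cycles are edge-disjoint.\qed

\section{Proof of Theorem~\ref{thm:main}: when $\log^{300}n<k\le n/100$}

\subsection{The exposure}
Now let
\[
w=\sqrt{k\ell},\qquad s_1=k^{0.78},\qquad s_2=k^{0.62},\qquad s_3=s_4=k^{0.49},\qquad p^+=2k/n.
\]
Define $p_0<p_1<\dots<p_4$ by
\[
(n-1)p_4=k+1.3w,\qquad (n-1)(p_j-p_{j-1})=s_j\quad(1\le j\le 4).
\]
Put $R_j=\Gamma(p_j)\setminus\Gamma(p_{j-1})$ and $d_0=(n-1)p_0$, and note that $d_0<k$. Let $L$ be the set of vertices having a degree less than $d_0-1.2w$ in $\Gamma(p_0)$.

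\begin{lemma}\label{lem:typical2}
The following hold with probability $1-O(n^{-10})$.
\begin{enumerate}
\item[(U1)] $p_4<\tau_k\le p^+$.
\item[(U2)] $|L|\le n^{0.4}$, and every vertex is joined to $L$ by at most $2k^{0.4}$ edges of $\Gamma(p^+)$.
\item[(U3)] All degrees of $R_j$ are $s_j\pm k^{0.4}$ for $1\le j\le4$, and $\Delta(\Gamma(p_4))\le n/50$.
\item[(U4)] $\Gamma(p_0)$ satisfies \eqref{disc} with $p=p_0$.
\end{enumerate}
\end{lemma}

The next lemma describes one round. In its statement only $R$ is random.

\begin{lemma}\label{lem:round}
Let $\ell^{100}\le r\le n$ be an integer and let $|L|\le n^{0.4}$. Let $\Gamma$ be a graph or digraph on $V$ with $\Delta(\Gamma)\le n/50$, and let $H$ be a spanning subgraph of $\Gamma[W]$ with all degrees $\nu r\pm r^{3/4}$. Let $P_1,\dots,P_r$ be edge-disjoint green systems such that each vertex of $W$ lies on at most $r^{3/4}$ of them. Let $R$ contain each pair inside $W$ that is not in $\Gamma$, independently, with probability at least $r^{3/4}\ell^5/n$. Then with probability $1-O(n^{-5})$ there are edge-disjoint Hamilton cycles $C_1,\dots,C_r$ with
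\[
P_i\subseteq C_i\subseteq P_i\cup H\cup R\qquad(1\le i\le r).
\]
\end{lemma}

\noindent{\em Proof of Theorem~\ref{thm:main} (Case 2).}
We expose $\Gamma(p_0)$, then the arrival times of the pairs meeting $L$, and then $R_1[W],\dots,R_4[W]$ in turn. We stop if the information exposed so far contradicts (U1)--(U4). When $R_j[W]$ is exposed, it contains each pair inside $W$ that is not in $\Gamma(p_{j-1})$ independently, with probability at least $s_j/n$.

Apply Lemma~\ref{lem:green} with $\kappa=2k^{0.4}$. Divide the $h$ green systems into three groups, of sizes
\[
r_1=h-r_2-r_3,\qquad r_2=\lfloor s_1/\nu\rfloor,\qquad r_3=\lfloor s_2/\nu\rfloor.
\]
For $j=1,2,3$ we have
\begin{equation}\label{params}
r_j\ge\ell^{100},\qquad k^{0.4}=o(r_j^{3/4}),\qquad s_j\ge k^{0.025}r_j^{3/4}\ge\ell^5r_j^{3/4}.
\end{equation}

We first find $H_1\subseteq\Gamma(p_0)[W]$ with all degrees $\nu r_1\pm1$. Let $r=\nu r_1$ and $y=|W|p_0-r=(1.3+o(1))w$. By (U2), the degrees of $\Gamma(p_0)[W]$ are at least
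\[
d_0-1.2w-2k^{0.4}=r+(0.1+o(1))w\ge r+y/20.
\]
If $\nu=2$, replace each edge by two opposite edges. By (U4), Lemma~\ref{lem:factor} applies with $\kappa=0$ and $\beta=O(\sqrt k)=o(y)$, and gives an $r$-regular subdigraph. If $\nu=1$, this is $H_1$. If $\nu=2$, the edges used in exactly one direction form a graph with even degrees. Take alternate edges along an Euler tour of each of its components, and add the edges used in both directions. This gives $H_1$.

Suppose now that $j\le3$ and that $H_j\subseteq\Gamma(p_{j-1})[W]$ consists of unused edges and has all degrees $\nu r_j+O(k^{0.4})$. By \eqref{params} we may apply Lemma~\ref{lem:round} to $\Gamma(p_{j-1})$, $H_j$, $R_j[W]$ and the $j$th group of green systems. We obtain $r_j$ Hamilton cycles. For $j\le2$, let $H_{j+1}$ consist of the edges of $H_j\cup R_j[W]$ that lie on none of them. The cycles contribute exactly $\nu r_j$ to each degree, and at a vertex of $W$ only $O(k^{0.4})$ of this comes from green edges. By (U2) and (U3), the degrees of $H_{j+1}$ are therefore
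\[
\nu r_j+s_j-\nu r_j+O(k^{0.4})=\nu r_{j+1}+O(k^{0.4}),
\]
and we can continue. The three rounds give $h$ edge-disjoint Hamilton cycles.

In the odd case, apply Lemma~\ref{lem:robust} to the complement of $\Gamma(p_3)[W_0]$. It shows that $R_4$ contains a cycle with vertex set $W_0$. By (U1), every edge that we have used lies in $\Gamma(\tau_k)$. The total failure probability is $O(n^{-5})$.\qed

\subsection{Proof of Lemma~\ref{lem:typical2}}
We have $np_4(1-p_4)\ge0.98k$ and $1.35\sqrt{0.98}>1.3$. So Lemma~\ref{lem:mindeg} gives $\tau_k>p_4$. The bound $\tau_k\le p^+$ and (U3) follow from the Chernoff bound, and (U4) follows from Lemma~\ref{lem:disc}.

For (U2), let $S$ be a set of at most $n^{0.4}+2$ vertices, so that $|S|p_0=o(w)$. If $v\in S\cap L$, then one of the degrees of $v$ into $V\setminus S$ in $\Gamma(p_0)$ is at least $(1.2-o(1))w$ below its mean. These events, one for each $v\in S$, are independent of each other and of the pairs inside $S$. By the Chernoff bound each has probability at most $n^{-0.71}$.

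With $j=\lceil n^{0.4}\rceil$, the probability that $|L|\ge j$ is thus at most $\binom njn^{-0.71j}=n^{-\omega(1)}$. With $j=\lceil k^{0.4}\rceil$, the probability that some vertex is adjacent in $\Gamma(p^+)$ to $j$ vertices of $L$ is at most
\[
n\binom nj(2p^+)^jn^{-0.71j}\le n\left(4ek^{0.6}n^{-0.71}\right)^j=n^{-\omega(1)}.
\]
Two vertices are joined by at most two edges, so (U2) follows.\qed

\subsection{Proof of Lemma~\ref{lem:round}}
Let $t=r^{3/4}\ell$. If $\nu=2$, orient $H$ so that the in-degree and out-degree of each vertex differ by at most one. In both cases all degrees are now $r\pm r^{3/4}$.

\begin{claim}
There are edge-disjoint linear forests $F_1,\dots,F_r$ spanning $V$, with $P_i\subseteq F_i\subseteq P_i\cup H$, such that every vertex is the last vertex of a path in at most $t$ of them, and the first vertex of a path in at most $t$ of them.
\end{claim}
\begin{proof}
By Theorem~\ref{thm:alon}, we can partition $H$ into $r+\lfloor t/10\rfloor$ linear forests spanning $W$, some possibly without edges. Each vertex lacks an outgoing edge in at most $t/5$ of them, and likewise for incoming edges. Keep any $r$ of the forests and number them in a uniformly random order. To form $F_i$, delete from the $i$th forest all edges that meet $V(P_i)$, and then add $P_i$.

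Suppose that $v\in W$ is a last vertex in $F_i$. Then $v$ had no outgoing edge in the $i$th forest, or $v\in V(P_i)$, or the successor of $v$ in the $i$th forest lies on $P_i$. The first two possibilities account for at most $t/5+r^{3/4}$ values of $i$. For each forest, the successor of $v$ lies on at most $r^{3/4}$ green systems. So the probability that the third possibility occurs $j=\lceil t/5\rceil$ times is at most
\[
\binom rj\left(\frac{r^{3/4}}{r-j}\right)^j\le\left(\frac{10e}{\ell}\right)^j=n^{-\omega(1)}.
\]
The same applies to first vertices, so some numbering works.
\end{proof}

Let $m_i$ be the number of paths of $F_i$, so that $\sum_im_i\le tn$. Define
\[
\rho_i=\min\left\{1,\ \frac tr+\frac{100m_i}{n}\right\}.
\]
Then $\sum_i\rho_i\le101t$, and $\rho_in\ge n^{3/4}$. Form $F_i^*$ by deleting each edge of $F_i\setminus P_i$ with probability $\rho_i$, all choices being independent. A first or last vertex of a path of $F_i^*$ is {\em old} if it already had that role in $F_i$. All these vertices lie in $W$.

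Call $(u,v)$ {\em $i$-eligible} if $u$ is the last vertex of a path of $F_i^*$, $v$ is the first vertex of another path of $F_i^*$, $uv\notin\Gamma$, and either $\rho_i=1$ or $u$ and $v$ are not both old. Let $K_i$ be the digraph whose vertices are the paths of $F_i^*$ and whose edges correspond to the $i$-eligible pairs. A Hamilton cycle of $K_i$ extends $F_i^*$ to a Hamilton cycle on $V$.

\begin{claim}\label{cl:cut}
The forests $F_i^*$ can be chosen so that
\begin{enumerate}
\item[(a)] each $K_i$ has $N_i\ge0.9\rho_in$ vertices, and $\delta(K_i)\ge0.9N_i$;
\item[(b)] for every $(u,v)$, the sum of $1/\rho_i$ over those $i$ for which $(u,v)$ is $i$-eligible is at most $300t$.
\end{enumerate}
\end{claim}
\begin{proof}
The forest $F_i$ has at least $n-m_i-2|L|$ edges outside $P_i$, so $\mathbb EN_i\ge\rho_i(n-2|L|)$. By the Chernoff bound, the following hold with probability $1-n^{-\omega(1)}$ for all $i$. First, $N_i\ge0.9\rho_in$. Second, every vertex has at most $0.03\rho_in$ out-neighbours in $\Gamma$ that are first vertices of $F_i^*$ and are not old. Third, the same holds for in-neighbours and last vertices.

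If $\rho_i<1$ then $m_i\le0.01\rho_in$, and so $\delta(K_i)\ge N_i-1-0.04\rho_in$. If $\rho_i=1$, this bound follows directly from $\Delta(\Gamma)\le n/50$. This gives (a).

For (b) we may assume that $u,v\in W$ and $uv\notin\Gamma$. Then an edge of $F_i$ leaving $u$ is different from an edge of $F_i$ entering $v$. So $(u,v)$ is $i$-eligible with probability at most $\rho_i^2$, unless $u$ is a last vertex or $v$ is a first vertex of $F_i$. There are at most $2t$ such exceptional $i$, and for them the probability is at most $\rho_i$. Hence the sum in (b) has mean at most $103t$. Its terms are independent and at most $r/t$. By the Chernoff bound, it exceeds $300t$ with probability $\exp(-\Omega(t^2/r))=n^{-\omega(1)}$.
\end{proof}

Fix such forests; they do not depend on $R$. Let $q_i=2\ell^3/(\rho_in)$, so that $q_i\ge\ell^3/N_i$. Consider a pair, and the indices $i$ for which it is $i$-eligible (in either direction, if $\nu=2$). By Claim~\ref{cl:cut}(b), the sum of $2q_i$ over these indices is at most
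\[
2400\,t\ell^3/n\le r^{3/4}\ell^5/n.
\]
We can therefore give each edge of $R$ at most one random label, independently, in such a way that each $i$-eligible pair lies in $R$ and gets label $i$ with probability exactly $2q_i$.

Fix $i$. A pair corresponds to at most two edges of $K_i$. So the random subdigraph of $K_i$ with edge probability $q_i$ can be coupled with the labels so that all its edges correspond to pairs labelled $i$. By Lemma~\ref{lem:robust} it is Hamiltonian with probability at least $1-n^{-10}$, and this gives $C_i$. Different cycles use different forests and different labels, so they are edge-disjoint. The union bound over $i$ completes the proof.\qed

\section{Proof of Theorem~\ref{thm:main}: when $k>n/100$}

\begin{lemma}\label{lem:typical3}
A.a.s.\ every $\Gamma_m$ that contains at least $1/100$ of all pairs has the following properties, where $z=\Delta(\Gamma_m)-\delta(\Gamma_m)+1$.
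\begin{enumerate}
\item[(D1)] $e(A,T)\ge|A||T|/200$ whenever $|A|,|T|\ge n^{0.8}$.
\item[(D2)] $z\le n^{0.6}$.
\item[(D3)] Unless $\Gamma_m$ is complete, at most $n/1000$ vertices have a degree less than $\delta(\Gamma_m)+zn^{-0.1}$.
\end{enumerate}
\end{lemma}

\noindent{\em Proof of Theorem~\ref{thm:main} (Case 3).}
Assume the conclusion of Lemma~\ref{lem:typical3}. If $\nu=2$, assume also that $\Gamma(\tau_2)$ is Hamiltonian, which a.a.s.\ holds. Let $k>n/100$ and $\Gamma=\Gamma(\tau_k)$, so that $\delta(\Gamma)=k$. In the odd case, obtain $\Gamma'$ from $\Gamma$ by removing a matching of size $\lfloor n/2\rfloor$. Otherwise let $\Gamma'=\Gamma$.

We first show that $\Gamma'$ has a $\nu h$-regular spanning subgraph. Let $x^{\pm}(v)=d^{\pm}_{\Gamma'}(v)-\nu h$, where the signs refer to out-degree and in-degree and are ignored if $\nu=2$. Then
\[
0\le d^{\pm}_\Gamma(v)-k\le x^{\pm}(v)\le z.
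\]
Let $J\subseteq\Gamma'$ have as many edges as possible, subject to $d_J^{\pm}\le x^{\pm}$. We claim that $d_J^{\pm}=x^{\pm}$. If $\Gamma$ is complete, then $x^{\pm}=0$ and there is nothing to prove.

Otherwise, suppose that the claim fails. If $\nu=1$ then $\sum x^+=\sum x^-$, and if $\nu=2$ then $\sum x$ is even. So there are vertices $u,v$, possibly equal, such that we may add one to the out-degree of $u$ in $J$ and also one to the in-degree of $v$. Choose disjoint sets $X$ and $Y$, each of size $\lfloor n/300\rfloor$, consisting respectively of out-neighbours of $u$ and in-neighbours of $v$ in $\Gamma'\setminus J$. By (D2) and (D3), we can do this while avoiding $u$, $v$ and the exceptional vertices of (D3).

By the maximality of $J$, every $b\in X$ has $d_J^-(b)=x^-(b)\ge zn^{-0.1}$. Let $A$ be the set of vertices that send an edge of $J$ to $X$. Since $\Delta(J)\le z$, we have $|A|\ge|X|n^{-0.1}=\Omega(n^{0.9})$. Similarly, the set $T$ of vertices that receive an edge of $J$ from $Y$ has size $\Omega(n^{0.9})$.

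By (D1), $\Gamma$ has $\Omega(n^{1.8})$ edges from $A$ to $T$. Only $O(n^{1.6})$ of them lie in $J$ or in $\Gamma\setminus\Gamma'$, or meet $\{u,v\}$. Let $at$ be one of the others, and choose $ab,ct\in J$ with $b\in X$ and $c\in Y$. These two edges are distinct because $at\notin J$. Replacing them by the three distinct edges $ub$, $at$ and $cv$ contradicts the maximality of $J$.

So $H=\Gamma'\setminus J$ is $\nu h$-regular. Take $\eta$ from Theorem~\ref{thm:KO} with $\alpha=1/101$, and let $\mu=\eta/600$. By (D1) and (D2), $e_H(S,T)\ge|S||T|/300$ whenever $|S|,|T|\ge\eta n/2$. Hence, if $|S|\ge\eta n$, then fewer than $\eta n/2$ vertices have fewer than $\mu n$ in-neighbours in $S$. It follows that $H$ is a robust $(\mu,\eta)$-expander. By Theorem~\ref{thm:KO} it splits into $h$ Hamilton cycles.\qed

\subsection{Proof of Lemma~\ref{lem:typical3}}
Let $p\ge1/100$ be the proportion of pairs in $\Gamma_m$, and let $q=1-p$. With probability at least $n^{-2}$, $\Gamma(p)$ has exactly $m$ edges. So a property that fails in $\Gamma(p)$ with probability $O(n^{-10})$ a.a.s.\ holds for all the corresponding $\Gamma_m$. In this way Lemma~\ref{lem:disc} gives (D1). The Chernoff bound shows that all degrees are $(n-1)p+O(\sqrt{(qn+\ell)\ell})$, which gives (D2).

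For (D3), suppose first that $qn\ge n^{0.05}$. Let $\sigma=\sqrt{npq\ell}$, so that $z=O(\sigma)$. By Lemma~\ref{lem:mindeg}, $\delta<(n-1)p-1.35\sigma$. Let $A$ be the set of vertices of out-degree less than $(n-1)p-\sigma$. Applying Lemma~\ref{lem:disc} to the complement of $\Gamma(p)$, with $T=V$, we get
\[
(\sigma-1)|A|\le C\sqrt{nq\cdot|A|n}.
\]
Hence $|A|=O(n/\ell)$, and the same holds for in-degrees. All other degrees exceed $\delta$ by at least $0.35\sigma\ge zn^{-0.1}$.

Now suppose that $qn<n^{0.05}$. Then $z\le n^{0.1}$ and $\delta\ge n/2$. Let $\eps=1/2000$. By symmetry, it is enough to show that fewer than $\eps n$ vertices have out-degree exactly $\delta$. Run the process backwards, deleting random edges from the complete graph or digraph. Fix $j$ with $n/2\le j\le n-2$. Consider the first step at which at least $\eps n/2$ vertices have out-degree at most $j$, and let $S$ be the set of these vertices.

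Suppose that at some step $\delta=j$ and at least $\eps n$ vertices have out-degree $j$. Each deletion affects at most two vertices. So at least $\eps n/5$ deletions have been made since $S$ was defined, and none of them has lowered the out-degree of a vertex of $S$. But while $\delta\ge j$, each deletion does so with conditional probability at least $\eps/4$. The event in question therefore has probability $e^{-\Omega(n)}$, and we sum over $j$.\qed

\section{Proof of Lemmas~\ref{lem:factor} and~\ref{lem:robust}}\label{sec:technical}

\noindent{\em Proof of Lemma~\ref{lem:factor}.}
Write $\overline T=V(H)\setminus T$. If the subdigraph does not exist, then by the max-flow min-cut theorem there are sets $A,T$ with
\[
e(A,\overline T)<f^+(A)-f^-(T).
\]
The right-hand side equals $f^-(\overline T)-f^+(\overline A)$, so $(\overline T,\overline A)$ is such a pair of sets for the reversed digraph. Writing $a=|A|$ and $t=|T|$, we may therefore assume that $a+t\le N$. Since $(r-\kappa)t<ra$, we have $t<2a$, and hence $t\le2N/3$. Now
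\begin{align*}
e(A,V(H))-ra&<e(A,T)-(r-\kappa)t\\
&\le\frac{yat}{N}+\beta\sqrt{at}+\kappa t\le ya\left(\frac tN+0.004\right).
\end{align*}
If $a\le N/100$, the right-hand side is at most $0.024ya$, while the minimum degree condition makes the left-hand side at least $0.05ya$. If $a>N/100$, the right-hand side is less than $0.7ya$, while the left-hand side is at least $ya-\beta\sqrt{aN}\ge0.99ya$. Both cases are impossible.\qed\medskip

\noindent{\em Proof of Lemma~\ref{lem:robust}.}
The random subgraph can be coupled to contain $\lfloor\ell^{3/2}\rfloor$ independent random subgraphs, each with edge probability $q=\ell^{3/2}/N$. It suffices to show that one such subgraph is Hamiltonian with probability at least $1/2$.

Krivelevich, Lee and Sudakov~\cite{KLS} proved that there is a constant $C'$ with the following property. If a graph on $N$ vertices has minimum degree at least $N/2$, then its random subgraph with edge probability at least $C'\log N/N$ is a.a.s.\ Hamiltonian. This settles the case where $H$ is a graph.

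If $H$ is a digraph, apply this theorem to the graph of the pairs joined in both directions, which has minimum degree at least $0.8N$. We pass to the digraph by McDiarmid's coupling~\cite{M}. For one edge at a time, replace the single coin that governs both directions by two independent coins. A Hamilton cycle uses at most one of the two directions, so no such replacement lowers the probability of Hamiltonicity.\qed

\section{Conclusion}
We have shown that the minimum degree determines the largest packing of Hamilton cycles at every step of the random graph and digraph processes. It is natural to ask for the same in non-homogeneous models, such as the stochastic block model of~\cite{AFG}, or random subgraphs of a graph with minimum degree $(1/2+\eps)n$ (see~\cite{Fbib}). Our proof does not cover these. In particular, the proof of Lemma~\ref{lem:paths} relies on the symmetry of the complete digraph.

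\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, First occurrence of Hamilton cycles in random graphs, {\em Ann. Discrete Math.} 27 (1985), 173--178.

\bibitem{AS} N. Alon and J. Spencer, {\em The Probabilistic Method}, 3rd edition, Wiley, 2008.

\bibitem{A} M. Anastos, Packing Hamilton cycles in cores of random graphs, arXiv:2107.03527.

\bibitem{AB} M. Anastos and J. Briggs, Packing directed Hamilton cycles online, {\em SIAM J. Discrete Math.} 32 (2018).

\bibitem{AFG} M. Anastos, A. Frieze and P. Gao, Hamiltonicity of random graphs in the stochastic block model, arXiv:1910.12594.

\bibitem{B84} B. Bollob\'as, The evolution of sparse graphs, in {\em Graph Theory and Combinatorics}, Academic Press, 1984, 35--57.

\bibitem{Bbook} B. Bollob\'as, {\em Random Graphs}, 2nd edition, Cambridge University Press, 2001.

\bibitem{BF} B. Bollob\'as and A. Frieze, On matchings and Hamiltonian cycles in random graphs, {\em Ann. Discrete Math.} 28 (1985), 23--46.

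\bibitem{BKW} O. Borodin, A. Kostochka and D. Woodall, List edge and list total colourings of multigraphs, {\em J. Combin. Theory Ser. B} 71 (1997), 184--204.

\bibitem{CCIW} Y. Chen, Y. Chen, S. Im and Y. Wang, Hitting time for Hamilton cycles in pseudorandom graphs, arXiv:2603.05269.

\bibitem{CF} C. Cooper and A. Frieze, Edge disjoint Hamilton cycles in random digraphs of constant minimum degree, arXiv:2604.11633.

\bibitem{DGMS} N. Dragani\'c, S. Glock, D. Munh\'a Correia and B. Sudakov, Optimal Hamilton covers and linear arboricity for random graphs, {\em Proc. Amer. Math. Soc.} 153 (2025).

\bibitem{FKL} A. Ferber, G. Kronenberg and E. Long, Packing, counting and covering Hamilton cycles in random directed graphs, {\em Israel J. Math.} 220 (2017), 57--87.

\bibitem{F88} A. Frieze, An algorithm for finding Hamilton cycles in random directed graphs, {\em J. Algorithms} 9 (1988), 181--204.

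\bibitem{Fbib} A. Frieze, Hamilton cycles in random graphs: a bibliography, arXiv:1901.07139.

\bibitem{FK} A. Frieze and M. Krivelevich, On two Hamilton cycle problems in random graphs, {\em Israel J. Math.} 166 (2008), 221--234.

\bibitem{Karp} R. Karp, A patching algorithm for the nonsymmetric traveling-salesman problem, {\em SIAM J. Comput.} 8 (1979), 561--573.

\bibitem{KKO} F. Knox, D. K\"uhn and D. Osthus, Edge-disjoint Hamilton cycles in random graphs, {\em Random Structures Algorithms} 46 (2015), 397--445.

\bibitem{KLS} M. Krivelevich, C. Lee and B. Sudakov, Robust Hamiltonicity of Dirac graphs, {\em Trans. Amer. Math. Soc.} 366 (2014), 3095--3130.

\bibitem{KS} M. Krivelevich and W. Samotij, Optimal packings of Hamilton cycles in sparse random graphs, {\em SIAM J. Discrete Math.} 26 (2012), 964--982.

\bibitem{KO1} D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, {\em Adv. Math.} 237 (2013), 62--146.

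\bibitem{KO2} D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: applications, {\em J. Combin. Theory Ser. B} 104 (2014), 1--27.

\bibitem{LR} J. Lei and A. Rinaldo, Consistency of spectral clustering in stochastic block models, {\em Ann. Statist.} 43 (2015), 215--237.

\bibitem{M} C. McDiarmid, Clutter percolation and random graphs, {\em Math. Programming Stud.} 13 (1980), 17--25.

\end{thebibliography}

\end{document}
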